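# A Noether–Castelnuovo theorem for noncommutative planes and quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The function field of a noncommutative projective plane or quadric, if it is not finite over its centre, is the Weyl skew field, the skew field of a quantum plane, or a Sklyanin skew field. We find generators for the automorphism group in all three cases. Every automorphism is a product of inner automorphisms, maps preserving a ruling, and maps switching the two rulings of a quadric. In particular, the skew field of the quantum plane has no wild automorphisms. The main tool is an intersection number for simple modules that depends only on the function field.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic zero, and automorphisms are $k$-linear.

A three-dimensional Artin–Schelter regular algebra generated in degree one defines a noncommutative plane or quadric. De Naeghel and Marconnet [DM] classified the line bundles on generic noncommutative quadrics defined by cubic algebras. Here we determine the birational self-maps of noncommutative planes and quadrics, that is, the automorphisms of their function fields. A function field that is not finite over its centre is of one of three kinds [SV, §13].

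**I. The Weyl skew field.** $D=\operatorname{Frac}k\langle x,y\rangle/(yx-xy-1)$.

**II. The quantum skew field.** $D=\operatorname{Frac}k\langle x,y\rangle/(yx-qxy)$, where $q\in k^*$ is not a root of unity.

**III. The Sklyanin skew field.** Let $E$ be an elliptic curve and let $a,c\in k(E)$ have degree two. Let $\iota_1,\iota_0$ be the involutions with fixed fields $k(a),k(c)$. Assume that the translation $\tau=\iota_1\iota_0$ has infinite order. Put $W=\langle\iota_0,\iota_1\rangle$ and $e_i=(1+\iota_i)/2$. The Goldie quotient ring $Q$ of $k(E)\rtimes W$ has dimension two over the skew field $k(E)(\tau)$. Hence $Q\cong M_2(D)$, where
$$D=e_0Qe_0\cong k(E)(\tau)^{\iota_0}.$$
Remark 2.3 identifies this $D$ with the function field of a Sklyanin algebra.

In case III we have $e_1fe_0\ne0$ for $0\ne f\in k(E)$. So
$$\theta(f)=(e_0e_1e_0)^{-1}e_0e_1fe_0$$
defines an injective linear map $k(E)\to D$, characterized by $e_1fe_0=e_1e_0\theta(f)$. The elements $\theta(a),\theta(c)$ generate $D$. There are three natural families of automorphisms (see §2).

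* *Gauge maps:* $\theta(f)\mapsto\theta(h)^{-1}\theta(hf)$, for $h\in k(E)^*$.
* *Curve maps:* an automorphism of $E$ normalizing $W$ acts on $Q$, and so gives an element of $\operatorname{Out}Q=\operatorname{Out}D$.
* *Switches:* let $\rho$ be a translation, put $b=\rho^*a$ and $d=\rho^*c$, and assume $k(b)\ne k(a),k(c)$. Choose $u\in k(E)$ with divisor $(a)_\infty+(d)_\infty-(b)_\infty-(c)_\infty$. The switch is
$$s_\rho:\quad\theta(a)\mapsto\theta(b),\qquad\theta(c)\mapsto\theta(u)^{-1}\theta(ud).$$

**Theorem.** *The group $\operatorname{Aut}D$ is generated by the inner automorphisms together with the following maps.*

* *Case I: $(x,y)\mapsto(x,y+f(x))$ and $(x,y)\mapsto(x+f(y),y)$ for rational functions $f$, and $(x,y)\mapsto(x^{-1},-x^2y)$.*
* *Case II: $(x,y)\mapsto(x,f(x)y)$ and $(x,y)\mapsto(xf(y),y)$ for nonzero rational functions $f$.*
* *Case III: the gauge maps, curve maps and switches.*

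### Previous work

The classical Noether–Castelnuovo theorem gives generators for $\operatorname{Aut}k(x,y)$, and Blanc [Bl] proved a symplectic version. Dixmier [Di] found generators for the automorphism group of the Weyl algebra. Case I is the corresponding result for its skew field.

Alev and Dumas [AD] raised the problem in case II and solved it for an iterated Laurent series completion. Artamonov and Cohn [AC] factored automorphisms of $D$ into elementary maps and conjugation by a Laurent series. Fryer [Fr] showed that this series need not lie in $D$, and that conjugation by such a series can map $D$ onto a proper subring. Whether wild automorphisms exist remained open.

In case III, Presotto and Van den Bergh [PV] constructed noncommutative Cremona transformations. Rogalski, Sierra and Stafford [RSS] and Rains [Ra] developed blowing down and related birational transformations, and [RSS] notes the lack of an analogue of Zariski's factorization theorem. These works construct birational maps. To my knowledge, a factorization of an *arbitrary* automorphism of the function field was not known in any of the three cases.

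### Method

An automorphism carries the fibres of a ruling to a family of differential or difference modules. We show that a middle-cohomology intersection number is invariant under all automorphisms. Thus the members of this family are rigid and have intersection number zero with one another. We then lower their rank by an elementary automorphism that does not depend on the member.

Rank reduction for rigid connections is due to Katz [Ka] and, for irregular singularities, to Arinkin and Deligne [Ar]. Lemma 5.1 adapts Arinkin's estimates. Invariance of rigidity under particular transforms was proved in [Ka], [BE] and [SY]. The dihedral model, and the view of difference equations as sheaves on noncommutative surfaces, appear in [Ra]. The switch is an explicit form of the exchange of rulings on the quadrics of [V2] and [Ra].

## 2. The elliptic generators

A *frame* in a noncommutative division $k$-algebra $D'$ is a linear map $\theta':k(E)\to D'$ whose image generates $D'$ as a division ring, with $\theta'(1)=1$ and
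$$\theta'(f_1ff_0)=\theta'(f_1)\theta'(f)\theta'(f_0)\qquad(f_1\in k(a),\ f_0\in k(c)).$$
Since $k(E)=k(c)+a\,k(c)$, the elements $\theta'(a),\theta'(c)$ then generate $D'$.

**Lemma 2.1.** *The map $\theta$ is a frame. Every frame $\theta'$ equals $s\theta$ for an isomorphism $s:D\to D'$.*

*Proof.* Both $k(E)$ and $\iota_0$ act on the two-dimensional $D'$-space $V=k(E)\otimes_{k(c)}D'$. The kernel $V_-$ of $f\otimes z\mapsto\theta'(f)z$ is a $k(a)$-stable line. Choose $h_1\in k(E)^*$ with $\iota_1h_1=-h_1$, and put $V_+=h_1V_-$. If $V_+=V_-$, then $\theta'$ is multiplicative and $D'$ is commutative. So $V=V_+\oplus V_-$.

Let $\iota_1$ act by $\pm1$ on $V_\pm$. This gives an action of the simple ring $k(E)\rtimes W$ on $V$. Its $e_0$-corner embeds in $D'$, and the embedding extends to $s:D\to D'$. The identity $e_1(f\otimes1)=e_1(1\otimes\theta'(f))$ gives $s\theta=\theta'$, so $s$ is onto.

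The multiplication rule for $\theta$ is immediate from its definition. For $\theta$ itself, the construction gives left multiplication on $V=Qe_0$. This action is defined over the division ring generated by the image of $\theta$, so that division ring is $D$. ∎

The gauge map for $h$ is induced by the automorphism of $k(E)\rtimes W$ that fixes $k(E)$ and $\iota_0$ and sends $\iota_1$ to $h^{-1}\iota_1h$.

**Lemma 2.2.** *The switch $s_\rho$ is an automorphism of $D$.*

*Proof.* The divisor defining $u$ has degree zero and sum zero, so $u$ exists. The functions $1,b,c,bc$ form a basis of $H^0(E,\mathcal O((b)_\infty+(c)_\infty))$. Their span therefore contains $u,ua,ud,uad$.

Let $k(b)$ act on $D$ on the left through $b\mapsto\theta(b)$. Let $\theta'$ be the $k(b)$-linear map with $\theta'(1)=1$ and $\theta'(c)=\theta(c)$. It agrees with $\theta$ on the span of $1,b,c,bc$.

Put $z=\theta(u)^{-1}\theta(ud)$. Since $\theta$ is injective, $z\notin k$. We have $\theta'(fd)=\theta'(f)z$ for $f=u$ and $f=ua$. These form a $k(b)$-basis of $k(E)$, so the identity holds for every $f$. The image of $\theta'$ contains $\theta(c)$, $\theta(u)$ and $\theta(a)\theta(u)$, so it generates $D$. Thus $\theta'\rho^*$ is a frame, and Lemma 2.1 applies. ∎

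**Remark 2.3.** Consider a cubic regular algebra with generators $X,Y$, smooth point curve $E$, and translation $\sigma$ of infinite order, as in [DM]. The elements $z_n=X^nYX^{-n-1}$ generate its function field. The two cubic relations become two ordered trilinear relations in $z_n,z_{n+1},z_{n+2}$, so $z_0,z_1$ already generate it.

The same relations cut out $E\subset(\mathbb P^1)^3$, with coordinates $a$, $b=\sigma^*a$, $c=\sigma^*b$. Eliminating $b$ gives the biquadratic equation of $E$ in $a,c$. Hence the relations present $k(E)$ as a $k(a)$–$k(c)$-bimodule on the generators $1,b$. It follows that $(1,a,b,c)\mapsto(1,z_0,z_1,z_2)$ extends to a frame, and the function field is $D$. Quadratic Sklyanin algebras have the same function fields by [PV].

## 3. A birationally invariant intersection number

### 3.1. Three rings

We treat the three cases together, with the following notation.

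| Case | $C$ | $W$ | $B_k$ |
|---|---|---|---|
| I | $\mathbb P^1$ | trivial | $k(x)[y;d/dx]$ |
| II | $\mathbb P^1$ | generated by $y:x\mapsto qx$ | $k(x)\rtimes W$ |
| III | $E$ | $\langle\iota_0,\iota_1\rangle$ | $k(E)\rtimes W$ |

The ring $B_k$ is simple and noetherian, with centre $k$. Let $Q$ be its Goldie quotient ring, so $Q=D$ in cases I and II.

Fix an algebraically closed extension $K/k$ of infinite transcendence degree, and put $\Gamma=\operatorname{Aut}(K/k)$. A point, function or divisor is *constant* if it is defined over $k$. A module is *constant* if its isomorphism class is fixed by $\Gamma$. We write $\hom$, $\operatorname{end}$ and $h^0$ for dimensions over $K$.

Put $F=K(C)$ and $A=k(C)\otimes_kK$. Then $A$ is a Dedekind domain. Its maximal ideals $\mathfrak m_t$ correspond to the nonconstant points $t\in C(K)$, that is, to the $k$-embeddings $t:k(C)\to K$. On these points $W$ acts freely, $\Gamma$ acts transitively, and the two actions commute.

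The simple noetherian ring $R=B_k\otimes_kK$ has two Ore localizations,
$$B=F\otimes_AR,\qquad T=Q\otimes_kK.$$
Modules over $B$ are differential or difference modules over $F$. The group $\operatorname{Aut}Q$ acts on $T$. Put $\delta_t=R/R\mathfrak m_t$.

**Lemma 3.1.**

1. *$R$ is hereditary, and its simple modules have endomorphism ring $K$.*
2. *A simple $R$-module is either some $\delta_t$ or is $A$-torsion-free. Moreover $\delta_t\cong\delta_{t'}$ if and only if $t'\in Wt$.*
3. *For $\Lambda=B$ or $T$, localization is a bijection from the simple $R$-modules it does not kill to the simple $\Lambda$-modules.*
4. *A simple $R$-module killed by localization to $T$ is constant.*

*Proof.* In case I, $\delta_t$ is the usual delta module. Otherwise $\delta_t=\bigoplus_wA/\mathfrak m_{wt}$ as an $A$-module. So $\delta_t$ is simple with endomorphism ring $K$, and (2) follows. Any other simple module embeds in a simple $B$-module. The latter is finite-dimensional over $F$, and so has endomorphism ring $K$.

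Finitely generated $A$-torsion $R$-modules are filtered by the $\delta_t$, which have projective dimension at most one. If $N$ is $A$-torsion-free, then $R\otimes_AN$ is flat. The standard resolution of $N$ over an Ore extension, or the Mayer–Vietoris resolution in case III, has length one. Its terms are sums of summands of $R\otimes_AN$. So all modules have flat dimension at most one, proving (1).

Finitely generated torsion $R$-modules therefore have finite length [MR, §5.4], which gives (3). A module as in (4) contains a simple $B_k$-submodule $M_k$. Since $\operatorname{End}M_k=k$, it equals $M_k\otimes K$. ∎

We use (3) to regard simple $B$-modules and simple $T$-modules as simple $R$-modules. The *rank* of an $R$-module $M$ is $\dim_F(F\otimes_AM)$.

### 3.2. The intersection number

Let $v$ be the vector field $d/dx$, $x\,d/dx$, or a nonzero invariant vector field on $E$, respectively. The algebra $R$ is Calabi–Yau of dimension two. In particular there are natural isomorphisms
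$$HH^1(R,X)\cong HH_1(R,X)\tag{3.1}$$
for $K$-central bimodules $X$ [V1]. In cases I and II, $R$ is a localization of the Weyl algebra or of the quantum torus. In case III this is duality for smash products [Fa], [LM]. Indeed, $A$ has duality in dimension one with dualizing module $Av$, and $W$ has Poincaré duality in dimension one over $K$. The orientation character and the action on $v$ are both the sign character, so the two twists cancel.

For a simple module $M$, put $M^\vee=\operatorname{Ext}^1_R(M,R)$. Dualizing a projective resolution gives
$$\operatorname{Ext}^1(M,N)=M^\vee\otimes_RN,\qquad\operatorname{Hom}(M,N)=\operatorname{Tor}_1(M^\vee,N).$$
By (3.1), $HH^1(R,M\otimes_KM^\vee)\cong\operatorname{End}M=K$. Let $\Delta:R\to M\otimes_KM^\vee$ be a derivation representing a generator.

Write $*$ for the $K$-linear dual. The action $z(m,\lambda)=(zm+\Delta(z)\lambda,z\lambda)$ on $M\oplus(M^\vee)^*$ defines an extension
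$$0\to M\to\widehat M\to(M^\vee)^*\to0.\tag{3.2}$$
For a simple module $L$, define $i(L,M)$ to be the rank of the connecting map
$$\operatorname{Ext}^1(M,L)^*=\operatorname{Hom}(L,(M^\vee)^*)\longrightarrow\operatorname{Ext}^1(L,M).$$

Let $\mathbb A$ be the adele ring of $F$. For a $B$-module $N$ of finite rank, put $N_{\mathbb A}=\mathbb A\otimes_FN$. With $H^j(-)=\operatorname{Ext}^j_B(F,-)$, put
$$H^1_{\rm mid}(N)=\ker\bigl(H^1(N)\to H^1(N_{\mathbb A})\bigr).$$

**Proposition 3.2.**

1. *The same definition of $i$ makes sense over $\Lambda=B$ or $T$, and gives the same number for modules that survive localization. In particular, $\operatorname{Aut}Q$ preserves $i$ on simple $T$-modules.*
2. *If $L,M$ have positive rank, then $i(L,M)=\dim H^1_{\rm mid}(\operatorname{Hom}_F(L,M))$.*
3. *$i(\delta_t,\delta_{t'})=0$ for all $t,t'$.*
4. *$i(\delta_t,M)=\operatorname{rank}M$ for $t$ outside finitely many $W$-orbits.*

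*Proof.* (1) Write $M_\Lambda=\Lambda\otimes_RM$, so that $M_\Lambda^\vee=M^\vee\otimes_R\Lambda$. Derivations into a $\Lambda$-bimodule extend uniquely from $R$ to $\Lambda$. Hence (3.1) gives
$$HH^1(\Lambda,M_\Lambda\otimes M_\Lambda^\vee)\cong\operatorname{Tor}_1^R(M_\Lambda^\vee,M_\Lambda)=\operatorname{End}M_\Lambda=K.$$
By naturality, this space is spanned by the extension of $\Delta$. So the connecting map over $\Lambda$ is the composite
$$\operatorname{Ext}^1_\Lambda(M_\Lambda,L_\Lambda)^*\to\operatorname{Ext}^1_R(M,L)^*\to\operatorname{Ext}^1_R(L,M)\to\operatorname{Ext}^1_\Lambda(L_\Lambda,M_\Lambda).$$
The last arrow is injective because $\operatorname{Hom}_R(L,M_\Lambda/M)=0$. Exchanging $L$ and $M$ shows that the first arrow is surjective. The rank is therefore unchanged.

(2) Work over $B$. The standard resolution gives $M^\vee=\operatorname{Hom}_F(M,\Omega_F)$. The residue pairing identifies $M_{\mathbb A}/M$ with $(M^\vee)^*$ as a $B$-module.

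Choose an open, linearly compact complement to $F$ in $\mathbb A$. An $F$-basis of $M$ then gives a decomposition $M_{\mathbb A}=M\oplus M_+$. For $z\in B$, the component $M_+\to M$ of $z$ is continuous, so it lies in $M\otimes M^\vee$. This defines a derivation $B\to M\otimes M^\vee$.

This derivation is not inner, even on $F$. Otherwise $M$ would have an open $F$-stable complement, whereas every open subspace spans $M_{\mathbb A}$ over $F$. Thus (3.2) is, up to a scalar, the sequence $0\to M\to M_{\mathbb A}\to M_{\mathbb A}/M\to0$. This proves (2).

(3) and (4). Modulo commutators with $A$, the restriction $\Delta|_A$ has the form $f\mapsto v(f)\eta$, with $\eta\in M\otimes_AM^\vee$. We have $\operatorname{Ext}_R^j(\delta_t,-)=\operatorname{Ext}_A^j(A/\mathfrak m_t,-)$. So the connecting map is contraction with $\Delta(\pi)$, where $\pi$ is a uniformizer at $t$. Hence $i(\delta_t,M)$ is the rank of the tensor
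$$\eta(t)\in(M/\mathfrak m_tM)\otimes(M^\vee/M^\vee\mathfrak m_t).$$

Suppose $M=\delta_{t'}$. In case I, $M/\mathfrak m_tM=0$. In the other cases, applying $\Delta$ to $wfw^{-1}$ shows that $\eta$ is $W$-invariant up to sign. Its support is finite and all $W$-orbits are infinite, so $\eta=0$.

Suppose $M$ has rank $r>0$. The derivation in (2), restricted to $F$, is a sum of $r$ copies of one non-inner derivation $F\to F\otimes_K\Omega_F$. The assignment $\Delta\mapsto\eta$ is the duality isomorphism $HH^1(F,X)\cong HH_0(F,X)$. So $\eta$ has generic rank $r$. Outside finitely many orbits, $M$ and $M^\vee$ are locally free of rank $r$ over $A$. This proves (4). ∎

### 3.3. An index formula

Put $\chi(N)=\hom(F,N)-\dim H^1_{\rm mid}(N)+\hom(N,F)$, and $\chi(L,M)=\chi(\operatorname{Hom}_F(L,M))$. For simple $B$-modules,
$$\chi(L,M)=2\hom(L,M)-i(L,M).\tag{3.3}$$

The groups $H^j(N)$ are computed by a two-term complex $\mathsf d:\mathsf C^0(N)\to\mathsf C^1(N)$. In the three cases it is
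$$N\xrightarrow{\nabla}N\otimes\Omega_F,\qquad N\xrightarrow{y-1}N,\qquad N^{\iota_0}\oplus N^{\iota_1}\to N.$$
Extend each term to a vector bundle $\mathcal U^j$ on its curve. In case III, $\mathcal U^0$ is a pair of bundles on the two lines $E/\iota_i$. Let $U^j\subset\mathsf C^j(N_{\mathbb A})$ be the product of the completed stalks.

**Lemma 3.3.** *Suppose that $\mathsf dU^0=U^1$, and that $H^0(N_{\mathbb A})\cap U^0$ has finite codimension $e$ in $H^0(N_{\mathbb A})$. Then $\chi(N)=\chi(\mathcal U^0)-\chi(\mathcal U^1)+e$.*

*Proof.* The map $\mathsf C^j(N)\to\mathsf C^j(N_{\mathbb A})/U^j$ has index $\chi(\mathcal U^j)$. The target complex has $H^0$ of dimension $e$, and its $H^1$ is $H^1(N_{\mathbb A})$. The cokernel of $H^1(N)\to H^1(N_{\mathbb A})$ is
$$H^1((N^\vee)^*)=\operatorname{Tor}_1(N^\vee,F)^*=\operatorname{Hom}(N,F)^*.$$
Now compare the alternating sum of the indices on terms with that on cohomology. ∎

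## 4. Reduction to lowering the rank

Let $G\subset\operatorname{Aut}Q$ be generated by the inner automorphisms and the maps in the Theorem. In case III, we extend automorphisms of $D$ entrywise to $Q=M_2(D)$, fixing $e_0$. We must prove that $G=\operatorname{Aut}Q$.

In case I, $G$ contains $SL_2(k)$ and the translations. Hence it contains every Möbius change of coordinate $(x,y)\mapsto(g(x),g'(x)^{-1}y)$. In case II, $G$ contains the scalings and the monomial maps given by $SL_2(\mathbb Z)$.

For $\varphi\in\operatorname{Aut}Q$, the *fibres of $\varphi$* are the simple modules
$$S_t^\varphi=T/T\varphi(\mathfrak m_t).$$
They are permuted transitively by $\Gamma$, so they have a common rank $r(\varphi)$.

**Proposition 4.1.** *If $r(\varphi)=0$, then $\varphi\in G$.*

*Proof.* We have $S_t^\varphi\cong S_{t'}^{\rm id}$ for some $t'$. The stabilizer of this isomorphism class in $\Gamma$ is
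$$\{\gamma:\gamma t\in Wt\}=\{\gamma:\gamma t'\in Wt'\}.$$
It maps onto $W$ in two ways, with kernels $\operatorname{Aut}(K/t(k(C)))$ and $\operatorname{Aut}(K/t'(k(C)))$.

The first kernel preserves the field $t'(k(C))$, so that field is algebraic over $t(k(C))$. Hence the image of the first kernel under the second map is a finite normal subgroup of $W$, and is trivial. By symmetry the two kernels coincide. Therefore $t=t'\alpha$ for an automorphism $\alpha$ of $k(C)$.

Now $S_{t'}^{\rm id}=Q\otimes_{k(C),t'}K$. Over $Q\otimes t(k(C))$, this is a sum of copies of $Q$, on which $t(f)$ acts by right multiplication by $\alpha(f)$. The same holds for $S_t^\varphi$, with $\varphi(f)$ in place of $\alpha(f)$. Both bimodule structures on $Q$ are simple, because the fibres are simple. So they are isomorphic, and $\varphi(f)g=g\alpha(f)$ for some $g\in Q^*$. After an inner automorphism, $\varphi$ preserves $k(C)$.

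The same description of $S_t^{\rm id}$ gives two further facts. Since $\operatorname{End}S_t^{\rm id}=K$, the field $k(C)$ is its own centralizer in $Q$. If a unit of $Q$ induces an automorphism $\beta$ of $k(C)$, then $\delta_t\cong\delta_{t\beta}$, so $\beta\in W$.

Consequently $\varphi|_{k(C)}$ normalizes $W$. In case II this means $\varphi(x)=\lambda x^{\pm1}$. In every case we can compose with an element of $G$ so that $\varphi$ fixes $k(C)$ pointwise.

The centralizer statement now gives $\varphi(y)=y+f(x)$ in case I and $\varphi(y)=f(x)y$ in case II. In case III it gives $\varphi(\iota_j)\in k(E)^*\iota_j$. By Hilbert 90, $\varphi(\iota_j)=h_j^{-1}\iota_jh_j$ for some $h_j\in k(E)^*$. So $\varphi$ is a gauge map composed with an inner automorphism. ∎

By induction, the Theorem follows from the next statement.

**Proposition 4.2.** *If $r(\varphi)>0$, there is $\psi\in G$ with $r(\psi^{-1}\varphi)<r(\varphi)$.*

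For the rest of the paper, fix $L=S_t^\varphi$, viewed as a simple $B$-module of rank $r>0$. Let $k_1$ be the algebraic closure of $t(k(C))$ in $K$. The construction of $L$ can be carried out over $k_1$, so $L$ and its local invariants are defined over $k_1$. Fix a conjugate $L'=\gamma_0L$, where $\gamma_0\in\Gamma$ satisfies $\gamma_0k_1\cap k_1=k$.

Proposition 3.2(1) and (3) give $i(\gamma L,L)=0$ for all $\gamma\in\Gamma$. Hence
$$\chi(\gamma L,L)=\begin{cases}2&\gamma t\in Wt,\\0&\text{otherwise.}\end{cases}\tag{4.1}$$
In particular $\chi(L,L)=2$ and $\chi(L',L)=0$. Since $L$ is not constant, (3.3) also gives
$$\chi(\ell,L)\le0\quad\text{for every constant $\ell$ of rank one.}\tag{4.2}$$

Given $\psi\in G$, take a generic point $\xi$, meaning one that is transcendental over $k_1$ and avoids finitely many given orbits. Proposition 3.2 gives
$$r(\psi^{-1}\varphi)=i(\delta_\xi,S_t^{\psi^{-1}\varphi})=i(S_\xi^\psi,L).$$
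So it suffices to find $\psi\in G$ whose generic fibre $P$ has rank one and satisfies
$$-\chi(P,L)<r.\tag{4.3}$$

We recognize fibres as follows. Suppose that $z\in R$, that $T/Tz$ is simple, and that $B/Bz$ is nonconstant of rank one. By Lemma 3.1(4), they come from the same composition factor of $R/Rz$. The same holds for $Te_0/Tz$ and $Be_0/Bz$ when $z\in Re_0$.

## 5. The Weyl skew field

### 5.1. Local invariants and fibres

Let $z$ be the coordinate $x-p$ or $1/x$ at $p\in\mathbb P^1(K)$. By the Levelt–Turrittin theorem [Ma, Ch. III], the completion $N_p$ of a rank $n$ module is a direct sum of irreducible modules $V$ tensored with unipotent Jordan blocks. Here $V=K((z^{1/d}))$, and $z\partial_z$ acts as $z\,d/dz+\omega$ with $\omega\in K[z^{-1/d}]$. The element $\omega$ is unique up to Galois conjugation and addition of $\frac1d\mathbb Z$. We call the $V$ the *components* of $N_p$.

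Let $|\omega|\ge0$ be the pole order. List the conjugates of all the $\omega$, with multiplicity, as $\omega_1,\dots,\omega_n$. Then
$$\chi(N)=2n-\sum_p\varepsilon(N_p),\qquad\varepsilon(N_p)=\sum_j(1+|\omega_j|)-h^0(N_p).\tag{5.1}$$
This is the usual Euler–Poincaré formula. To obtain it from Lemma 3.3, use the regular lattices at nonsingular points. At singular points use the lattices $z^mK[[z^{1/d}]]$ with $m\gg0$, which $\nabla$ maps bijectively onto $z^{m-|\omega|}K[[z^{1/d}]]\,dz/z$.

Put $\ell(f)=B/B(y-f)$. For $f\in k(x)$ and $\lambda\in k\setminus\mathbb Z$, the modules
$$\ell(f+\xi),\qquad\ell\Bigl(f+\frac{\lambda}{x-\xi}\Bigr)\tag{5.2}$$
are fibres of elements of $G$. Take $\psi(x)=y-f$ and $\psi(x)=x-(\lambda+1)(y-f)^{-1}$, respectively. We may also make any Möbius change of coordinate over $k$.

### 5.2. A local inequality

Let $p$ be a constant point, and let $\omega_1,\dots,\omega_r$ be the list for $L_p$. For $\ell\in k[z^{-1}]$, viewed also as a rank one formal module, put
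$$w'(\ell)=\varepsilon(\operatorname{Hom}(\ell,L_p)),\qquad w''(\ell)=\sum_j\max(1,|\omega_j-\ell|).$$
Let $w_p$ be the minimum of $2r$ and all the numbers $w'(\ell)$ and $w''(\ell)$.

**Lemma 5.1.** *Let $V$ be a component of $L'_p$ of rank $d$. Then $w_p\le\varepsilon(\operatorname{Hom}(V,L_p))/d$. If $V$ is nonconstant the inequality is strict, except possibly when $d=1$ and the polar part of its $\omega$ is constant.*

*Proof.* The right side equals
$$g=\sum_j(1+|\omega-\omega_j|)-\hom(V,L_p)/d.$$
If $V$ is nonconstant then $\hom(V,L_p)=0$, because $\gamma_0k_1\cap k_1=k$.

Suppose $d=1$ and the polar part is constant. Take $\ell=\omega$ if $V$ is constant, and let $\ell$ be the polar part of $\omega$ otherwise. Then $w'(\ell)\le g$.

In all other cases, let $\beta z^{-\mu}$ be the highest term of $\omega$ with a nonintegral exponent or a nonconstant coefficient. Then $\mu>0$. Let $\ell$ be the sum of the higher terms, and put $\nu_j=|\omega_j-\ell|$.

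If $\mu$ is an integer, then $\beta\notin k_1$. So $|\omega-\omega_j|=\max(\mu,\nu_j)$, and $g\ge r+w''(\ell)$.

Suppose $\mu$ has denominator $e\ge2$. An index with $\nu_j\ne\mu$ contributes $1+\max(\mu,\nu_j)$ to $g$. Let $n$ be the number of indices with $\nu_j=\mu$. By Galois symmetry, at most $n/e$ of the corresponding $\omega_j-\ell$ have leading coefficient $\beta$. Also $\hom(V,L_p)/d\le n/d^2\le n/e^2$. These $n$ indices, together with the $\hom$ term, therefore contribute at least $n\kappa$, where
$$\kappa=1+(1-1/e)\mu-1/e^2.$$
We have

* $\kappa\ge1$ if $\mu<1$, since $\mu\ge1/e$;
* $\kappa\ge\mu$ if $1<\mu<2$, since $\mu\le2-1/e$;
* $\kappa\ge2$ if $\mu>2$, since $\mu\ge2+1/e$.

Thus $g\ge w''(\ell)$ if $\mu<2$, and $g\ge2r$ if $\mu>2$. If $V$ is nonconstant, the term $-1/e^2$ can be dropped. Then every index contributes strictly more than is needed. ∎

### 5.3. Proof of Proposition 4.2 in case I

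Let $M=\sum\varepsilon(L_p)$, summed over nonconstant $p$. The nonconstant singular points of $L$ and $L'$ are disjoint. The function $\varepsilon$ is superadditive in short exact sequences. So $\chi(L',L)=0$, formula (5.1) and Lemma 5.1 give
$$\sum_{p\text{ constant}}w_p+2M\le2r.$$
We claim that
$$\sum_{p\text{ constant}}w_p+M<2r.\tag{5.3}$$

If not, then $M=0$, and every nonconstant component of every $L_p$ has rank one and constant polar part. Such a component exists, because $\chi(L',L)\ne\chi(L,L)$. Let $\lambda\in k_1\setminus k$ be the constant term of its $\omega$. Choose $\gamma\in\Gamma$ with $\gamma\lambda=\lambda+1$.

The modules $\operatorname{Hom}(\gamma L,L)$ and $\operatorname{Hom}(L',L)$ have the same pole orders. The first has at least as many formal horizontal sections at each point, and strictly more at one point. Hence $\chi(\gamma L,L)>0$, and (4.1) gives $\gamma t=t$. This is impossible, since $\lambda$ is algebraic over $k(t)$ and has an infinite $\gamma$-orbit. This proves (5.3).

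By (5.3), each $w_p$ equals $w'(\ell_p)$ or $w''(\ell_p)$ for some $\ell_p$. We take $\ell_p=0$ at nonsingular points. Since $w''\ge r$, the second option occurs at most once. If it occurs, move that point to $\infty$. Choose $f\in k(x)$ such that $\ell(f)$ has type $\ell_p$ at each finite constant point, and has type $\ell_\infty$ at $\infty$ up to the constant term.

If the second option occurs, take $P=\ell(f+\xi)$. Its local term at $\infty$ is $w''(\ell_\infty)+r$.

Otherwise choose $\lambda\in k$ so that $P=\ell(f+\lambda/(x-\xi))$ has type $\ell_\infty$ at $\infty$. If $\lambda\in\mathbb Z$, then $\chi(\ell(f),L)=2r-\sum w_p-M>0$, contradicting (4.2). So $\lambda\notin\mathbb Z$, and the point $\xi$ contributes $r$.

In both cases $P$ is a fibre from (5.2), and
$$-\chi(P,L)=\sum w_p+M-r<r.\qquad∎$$

## 6. The quantum skew field

### 6.1. Local invariants and fibres

A *place* is either a $q^{\mathbb Z}$-orbit in $K^*$ or one of the two *ends* $0,\infty$. A module $N$ of rank $n$ has $n$ *slopes* $\mu_{p,j}$ at each place $p$, defined as follows.

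At an end, put $z=x$ or $1/x$. The formal classification ([PS, Ch. 12], [PR]) writes $N_p$ as a direct sum of irreducible components $V$ tensored with unipotent Jordan blocks. Here $V=K((z^{1/d}))m$ with $ym=\alpha z^\mu m$, and $\mu$ has denominator $d$. The module $V$ is determined by its slope $\mu$ and its *exponent* $\alpha^d\in K^*/q^{\mathbb Z}$. We count this slope $d$ times.

For the orbits, mark one point in each. Extend $N$ to a vector bundle $\mathcal N$. Then $y\mathcal N=\mathcal N$ at almost all points. After finitely many modifications, this holds at all unmarked points of $K^*$. The slopes at an orbit are the integers giving the elementary divisors of $y\mathcal N$ relative to $\mathcal N$ at the marked point. They do not depend on the marking.

The slopes of a Hom module are the pairwise differences of slopes. We have
$$\sum_{p,j}\mu_{p,j}=0,\qquad\chi(N)=h^0(N_0)+h^0(N_\infty)-\tfrac12\sum_{p,j}|\mu_{p,j}|.\tag{6.1}$$
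Compare [RS]. To prove this, choose the lattices $z^lK[[z^{1/d}]]m$ with $l\gg0$ at the ends. The first formula says that $\deg y\mathcal N=\deg\mathcal N$.

For the second, apply Lemma 3.3 with $\mathcal U^0=\mathcal N$ and $\mathcal U^1=\mathcal N+y\mathcal N$. At each end, $y-1$ is a bijection between these lattices. On an orbit it is surjective: solve at the marked point and continue recursively in both directions. An invariant adele on an orbit is integral far out in both directions, hence everywhere. So $e=h^0(N_0)+h^0(N_\infty)$. Finally, the length of $\mathcal U^1/\mathcal U^0$ is $\sum\max(0,-\mu_{p,j})=\frac12\sum|\mu_{p,j}|$.

Put $\ell(f)=B/B(y-f)$. Its slope at $p$ is the total order of $f$ on $p$. Its exponents are the leading coefficients $\alpha_0,\alpha_\infty$ of $f$, and
$$\alpha_0/\alpha_\infty=\prod_{\zeta\in K^*}(-\zeta)^{\operatorname{ord}_\zeta f}.\tag{6.2}$$

Let $h\in k(x)^*$, and let $\beta(X)=(a_1X+a_0)/(b_1X+b_0)\in k(X)$ have degree one. For $\xi\notin k$, the module
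$$\ell\bigl(h(x)\beta(\xi x)\bigr)\tag{6.3}$$
is nonconstant, unless the zero and pole of $\beta$ lie in the same orbit in $k^*$. When it is nonconstant, it is a fibre of an element of $G$. Indeed, put
$$\psi(y)=\tilde y=h^{-1}y,\qquad\psi(x)=-(b_0\tilde y-a_0)^{-1}x(b_1\tilde y-a_1).$$
Then $\psi\in G$, and
$$(b_0\tilde y-a_0)(1-\xi\psi(x))=(b_1\xi x+b_0)(\tilde y-\beta(\xi x)).$$

### 6.2. Costs

From now on the slopes are those of $L$. Let $\bar\mu_p$ be their mean at $p$, and put $g_p(\nu)=\sum_j|\mu_{p,j}-\nu|$.

For $\nu\in\mathbb Z$ we define a cost $w_p(\nu)$. At an orbit, $w_p=g_p$. At an end, let $m_p(\nu)$ be the maximum of $\hom(V,L_p)$ over constant rank one modules $V$ of slope $\nu$, and put
$$w_p(\nu)=\min\{g_p(\nu)+2r-2m_p(\nu),\ \ g_p(\nu+1)+r,\ \ g_p(\nu-1)+r\}.$$

**Lemma 6.1.** *Suppose there are integers $\nu_p$, almost all zero and zero at nonconstant orbits, with $\sum\nu_p=0$ and $\sum w_p(\nu_p)<4r$. Then (4.3) holds for a fibre of the form (6.3).*

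*Proof.* Choose $h\in k(x)^*$ with slopes $\nu_p$. At each end, choose an option attaining the minimum.

The two ends cannot both use the second option, nor both the third. Otherwise the shifted integers would sum to $\pm2$. The first formula of (6.1) and the triangle inequality would then make the total cost at least $2r+2r$.

We construct $\beta$. Put its zero at an end using the second option, and its pole at an end using the third. At an end using the first option, prescribe a value of $\beta$ in $k^*$ so that (6.3) has the exponent of a maximizing $V$.

This gives a nonconstant module (6.3), unless both ends use the first option and the prescribed values have ratio in $q^{\mathbb Z}$. In that case some constant multiple $h'$ of $h$ has both desired exponents. Then $\chi(\ell(h'),L)=2r-\frac12\sum w_p(\nu_p)>0$, contradicting (4.2).

Let $P$ be the resulting module, with $\xi$ generic. The number of zeros and poles of $\beta$ in $k^*$ equals the number of ends using the first option. Each contributes $r/2$ to $-\chi(P,L)$. By (6.1),
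$$-\chi(P,L)\le\tfrac12\sum w_p(\nu_p)-r<r.\qquad∎$$

Write $\bar w_p$ and $\bar g_p$ for the piecewise linear interpolations of the values at integers. At an end, write $L_p=L_p^{\rm con}\oplus L_p^{\rm non}$, separating the constant and nonconstant components.

**Lemma 6.2.** *At an end $p$,*
$$r\,\bar w_p(\bar\mu_p)\le\sum_{i,j}|\mu_{p,i}-\mu_{p,j}|+2r^2-2\operatorname{end}L_p^{\rm con}.$$
*If equality holds, then either $L_p$ is constant, or all its components are nonconstant and have the same integer slope.*

*Proof.* Omit $p$ from the numerical notation. Shift the slopes by an integer so that $0$ minimizes $g$ on $\mathbb Z$. Put
$$b_\pm=\sum_j\min(1,\max(0,\pm\mu_j)),\qquad b=\max(b_+,b_-,m(0)).$$
Then $g(\pm1)-g(0)=r-2b_\pm\ge0$. Also $b_++b_-+m(0)\le r$. Hence $b_\pm+b\le r$.

We have $w(0)=g(0)+2r-2b$. For $\nu>0$, convexity gives $w(\nu)\le g(\nu-1)+r\le g(\nu)+2b_+$, and similarly for $\nu<0$. So $w\le g+2r-2b$ on $\mathbb Z$. Since $\bar g$ is convex,
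$$r\,\bar w(\bar\mu)\le\sum_i\bar g(\mu_i)+2r^2-2br.$$

For a composition factor $V$ of $L_p$, put $e(V)=\hom(V,L_p)$ if $V$ is constant, and $e(V)=0$ otherwise. Then $\operatorname{end}L_p^{\rm con}\le\sum_Ve(V)$. Since $\sum_ig(\mu_i)=\sum_{i,j}|\mu_i-\mu_j|$, it suffices to prove
$$(\bar g-g)(\mu)+2e(V)/d\le2b\tag{6.4}$$
for each $V$, where $V$ has rank $d$ and slope $\mu$.

If $\mu=0$, this follows from $e(V)\le m(0)$. By symmetry, assume $\mu>0$. Let $u,u_j$ be the fractional parts of $\mu,\mu_j$. An index $j$ contributes to $(\bar g-g)(\mu)$ only if $\mu_j$ and $\mu$ lie in the same open interval between consecutive integers. Its contribution is then
$$2\min(u,u_j)(1-\max(u,u_j))\le2\min(1,\mu_j).$$
The term $2e(V)/d$ adds at most $2/d^2$ for each index with $\mu_j=\mu$. For these indices,
$$2u(1-u)+2/d^2\le2\min(1,\mu),$$
because either $d=1$ and $\mu\ge1$, or $u\ge1/d$. Summing over $j$ bounds the left side of (6.4) by $2b_+$.

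If $V$ is nonconstant, the argument makes (6.4) strict unless $\mu=0$ and $b=0$. The condition $b=0$ says that all slopes are zero and no component is constant. ∎

### 6.3. Proof of Proposition 4.2 in case II

Let $M=\sum|\mu_{p,j}|$ and $M'=\sum\mu_{p,j}$, summed over nonconstant orbits. By (6.1), the equation $\chi(L',L)=0$ reads
$$\sum_{p\text{ constant}}\sum_{i,j}|\mu_{p,i}-\mu_{p,j}|+2rM=2\operatorname{end}L_0^{\rm con}+2\operatorname{end}L_\infty^{\rm con}.$$
Use convexity at the constant orbits and Lemma 6.2 at the ends. This gives
$$\sum_{p\text{ constant}}\bar w_p(\bar\mu_p)\le4r-2M.$$

Choose a constant orbit at which all slopes vanish, and replace its value $\bar\mu_p=0$ by $M'/r$. The values at constant places now sum to zero, and the interpolated cost has increased by $|M'|$.

We can round these values to integers with sum zero without increasing the cost. Indeed, the interpolated cost is affine on a unit cube containing them. The intersection of this cube with the hyperplane of sum zero has integral vertices.

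Adding the nonconstant orbits, with $\nu_p=0$, we obtain
$$\sum_pw_p(\nu_p)\le4r-M+|M'|\le4r.$$
If the total is less than $4r$, Lemma 6.1 finishes the proof. So assume that $|M'|=M$ and that equality holds in Lemma 6.2 at both ends.

We list the *parameters* of $L$. They are the nonconstant orbits $p$, each counted $\sum_j|\mu_{p,j}|$ times, and the $r$ exponents at each end where $L_p$ is nonconstant. Subtracting $\chi(L',L)=0$ from $\chi(L,L)=2$ gives
$$2=\operatorname{end}L_0^{\rm non}+\operatorname{end}L_\infty^{\rm non}+\tfrac12\sum_{p\text{ nonconstant}}\sum_{i,j}\bigl(|\mu_{p,i}|+|\mu_{p,j}|-|\mu_{p,i}-\mu_{p,j}|\bigr).$$
The right side is at least the number of parameters, and it vanishes if there are none. By (6.2) applied to $\det L$, a product of the parameters with powers $\pm1$ is constant. So there are exactly two parameters, represented by $\xi_1,\xi_2\in k_1\setminus k$.

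Suppose both are orbits, or both are exponents at the same end. In the first case their slopes have the same sign, because $|M'|=M$. So in either case $\xi_1\xi_2\in k^*$. The substitutions $\xi_1\mapsto\xi_2$ and $\xi_1\mapsto q\xi_2$ are involutions of $k(\xi_1)$. Extend them to $\gamma_1,\gamma_2\in\Gamma$.

Both extensions preserve all the local invariants of $L$. By (4.1), $\gamma_jt\in q^{\mathbb Z}t$. Since $\gamma_j^2$ fixes $\xi_1$ and $t$ is algebraic over $k(\xi_1)$, we get $\gamma_jt=t$. But $\gamma_1\gamma_2$ has an infinite orbit on $\xi_1$, which is algebraic over $k(t)$. This is a contradiction.

Hence some end carries exactly one parameter, so $r=1$. Write $L=\ell(f)$. Changing the basis vector, we can collect the zeros and poles of $f$ in each orbit at one point. Then $f$ has one of the forms
$$h(x)\,\xi x,\qquad h(x)(1-\xi x)^{\pm1},\qquad h(x)\bigl(1-(\xi x)^{-1}\bigr)^{\pm1},$$
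with $h$ constant and $\xi\notin k$. By (6.3), $L$ is itself a fibre of some $\psi\in G$. Thus $r(\psi^{-1}\varphi)=0$. ∎

## 7. The Sklyanin skew field

### 7.1. Local invariants

Let $\pi_i:E\to E/\iota_i$ be the two double covers. View each $W$-orbit as a graph whose edges are the fibres of $\pi_0$ and $\pi_1$. A free orbit is a line, and we mark one $\pi_0$-edge in it. Any other orbit is a half-line with a ramified fibre at its end, and we mark that edge.

A module $N$ of rank $n$ has a unique extension to a vector bundle $\mathcal N$ that is invariant across every unmarked edge. To construct it, start with any extension and transport its lattices inward along each half-line. This construction commutes with Hom.

At a marked edge with involution $\iota$, let $O_0$ be the local ring on $E/\iota$, and let $O$ be the semilocal ring of the fibre. Write $O=O_0\oplus O_0w$ with $\iota w=-w$. Let $H\subset N^\iota$ be the set of $w$-coordinates of elements of the lattice $\mathcal N$. Then $H$ is the smallest $O_0$-lattice with $\mathcal N\subset OH$. Put
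$$\mathcal T=OH/\mathcal N.$$
The map $H\to\mathcal T$ is onto, with kernel $\mathcal N\cap N^\iota$. It follows that $\mathcal N/O(\mathcal N\cap N^\iota)$ has the same length as $\mathcal T$.

Let $\mathcal T_N$ be the sum of these torsion sheaves over all marked edges, and let $|\mathcal T_N|$ be its length. Then
$$\chi(N)=2n-\tfrac12|\mathcal T_N|.\tag{7.1}$$
To see this, apply Lemma 3.3 with $\mathcal U^1=\mathcal N$, and with $\mathcal U^0$ the pair of bundles $\mathcal N_i=\pi_{i*}\mathcal N\cap N^{\iota_i}$. The map $U^0\to U^1$ is onto, by recursion outward from the marked edges. Every invariant adele is integral, so $e=0$. Finally, $2\deg\mathcal N_0+2\deg\mathcal N_1=2\deg\mathcal N-|\mathcal T_N|$, and Riemann–Roch gives (7.1).

The local construction of $\mathcal T$ applies to any lattice at a marked edge, and so does the next lemma.

**Lemma 7.1.**

1. *For lattices $\mathcal N_1,\mathcal N_2$ of ranks $n_1,n_2$, with torsion sheaves $\mathcal T_1,\mathcal T_2$, the torsion sheaf of their Hom lattice has length*
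$$n_1|\mathcal T_2|+n_2|\mathcal T_1|-2\hom(\mathcal T_1,\mathcal T_2).$$
2. *Suppose $\mathcal T$ needs $m$ generators at a point $p$ of the edge. Then the torsion sheaf of $\mathcal N(-\iota p)$ has length at most $|\mathcal T|+n-2m$.*

*Proof.* (1) The invariant elements of the Hom lattice are the maps $H_1\to H_2$ that induce a map $\mathcal T_1\to\mathcal T_2$. The map
$$\operatorname{Hom}_{O_0}(H_1,H_2)\to\operatorname{Hom}_O(OH_1,\mathcal T_2)$$
is onto. So the invariant elements have colength $n_1|\mathcal T_2|-\hom(\mathcal T_1,\mathcal T_2)$ in $\operatorname{Hom}(H_1,H_2)$. This colength doubles on tensoring with $O$. The Hom lattice itself has relative colength $n_1|\mathcal T_2|-n_2|\mathcal T_1|$ with respect to $O\operatorname{Hom}(H_1,H_2)$. Subtracting gives (1).

(2) Let $H'$ be the kernel of $H\to\mathcal T\to K^m$, where the last map is the fibre at $p$. Then $\mathcal N\subset H'+\mathfrak m_pOH$. The ideal $\mathfrak m_p\mathfrak m_{\iota p}$ is generated by a uniformizer of $O_0$, so $\mathfrak m_{\iota p}\mathcal N\subset OH'$. The colength of this inclusion is $|\mathcal T|+n-2m$. The claim follows from the minimality in the definition of $H$. ∎

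Let $\mathcal L$ be the bundle attached to $L$. For a divisor $Z$ supported on marked edges, let $\mathcal T(Z)$ be the torsion sheaf obtained from $\mathcal L(Z)$. Twisting does not change the endomorphism lattice. So (7.1), Lemma 7.1 and $\chi(L,L)=2$ give
$$r|\mathcal T(Z)|-\operatorname{end}\mathcal T(Z)=2r^2-2.\tag{7.2}$$

Let $\mathcal T^{\rm non}$ be the part of $\mathcal T_L$ at nonconstant points. The nonconstant orbits supporting $\mathcal T_L$ and $\mathcal T_{L'}$ are disjoint, and we mark them compatibly with $\gamma_0$. The parts at constant points are isomorphic. Therefore
$$\operatorname{end}\mathcal T^{\rm non}=\chi(L,L)-\chi(L',L)=2.$$
In particular, $\mathcal T^{\rm non}$ has length two and is cyclic at each point.

### 7.2. A Noether inequality

**Lemma 7.2.** *There is a constant divisor $Z$ of even degree, supported on marked edges, with $|\mathcal T(Z)|<4r$.*

*Proof.* Choose a constant $Z$, of any degree, minimizing $l=|\mathcal T(Z)|$. Let $m$ be the largest number of generators that $\mathcal T(Z)$ needs at a constant point of a marked edge, and let $p$ attain it. Minimality and Lemma 7.1(2) give $2m\le r$.

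We claim that $l+r-2m<4r$. If $m=0$, then $l=2$ and this is clear. If $m\ge1$, then $\mathcal T(Z)$ needs at most $m$ generators at every point. So $\operatorname{end}\mathcal T(Z)\le ml$, and (7.2) gives
$$(r-m)l<2r^2\le(r-m)(3r+2m).$$
The last inequality is equivalent to $(r-2m)(r+m)\ge0$. This proves the claim.

Thus both $Z$ and $Z-\iota p$ give length less than $4r$, and one of them has even degree. ∎

### 7.3. Proof of Proposition 4.2 in case III

For $f\in F^*$, let $\ell(f)=F\epsilon$ be the rank one module with $\iota_0\epsilon=\epsilon$ and $\iota_1(f\epsilon)=f\epsilon$.

Write $\equiv$ for congruence of divisors modulo fibres of $\pi_0$ and $\pi_1$. The group of congruence classes has a summand $\mathbb Z$ for each free orbit and $\mathbb Z/2$ for each other orbit. We have $wp\equiv\operatorname{sgn}(w)\,p$ for $w\in W$. The length $|\mathcal T(Z)|$ depends only on the class of $Z$. We claim that
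$$\chi(\ell(f),L)=2r-\tfrac12|\mathcal T(Z)|\quad\text{if }Z\equiv\operatorname{div}f.\tag{7.3}$$

Write the bundle of $\ell(f)$ as $\mathcal O(Y)\epsilon$. Away from marked edges, $Y$ is a sum of $\pi_0$-fibres and $Y+\operatorname{div}f$ is a sum of $\pi_1$-fibres. At a marked $\pi_0$-edge the Hom lattice is $\mathcal L(-Y)$, and $-Y\equiv\operatorname{div}f$ on that orbit. At a marked $\pi_1$-edge it is $\mathcal L(-Y-\operatorname{div}f)$. On that orbit $Y\equiv0$, and the sign does not matter because the class group is $\mathbb Z/2$. So (7.3) follows from (7.1).

Take $Z$ from Lemma 7.2. Add constant fibres to make its degree $-2$. Translations act transitively on divisor classes of degree two. Hence
$$Z\equiv\operatorname{div}h-(b)_\infty$$
for some $h\in k(E)^*$ and some translate $b=\rho^*a$. Let $j$ be the involution with fixed field $k(b)$.

If $j\in W$, then $(b)_\infty\equiv0$. Then (7.3) gives $\chi(\ell(h),L)>0$, contradicting (4.2). So $j\notin W$. In particular the switch $s_\rho$ is defined.

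For generic $\xi\in K$, put $P=\ell(h(b-\xi))$. The two zeros of $b-\xi$ lie in distinct nonconstant orbits, and $\mathcal T_L$ vanishes on both. Thus $P$ is nonconstant, and each zero adds $r$ to the length in (7.3). Therefore
$$-\chi(P,L)=\tfrac12|\mathcal T(Z)|-r<r.$$

It remains to show that $P$ is a fibre of an element of $G$. If $a(t')=\xi$, then $\delta_{t'}\cong Re_1/R(a-\xi)e_1$. Right multiplication by $e_1e_0$ gives
$$S_{t'}^{\rm id}\cong Te_0/T(\theta(a)-\xi).$$
Choose $h_1\in k(E)^*$ with $\iota_1h_1=-h_1$, and put $g=h/h_1$. Let $\psi$ be $s_\rho$ followed by the gauge map for $g$. Then
$$\psi(\theta(a))-\xi=\theta(g)^{-1}\bigl(\theta(gb)-\xi\theta(g)\bigr).$$
So $S_{t'}^\psi\cong Te_0/Tz$, where $z=e_1g(b-\xi)e_0$.

The generator $\epsilon$ of $Be_0/Bz$ is fixed by $\iota_0$, and $g(b-\xi)\epsilon$ is negated by $\iota_1$. Hence $Be_0/Bz=\ell(h(b-\xi))=P$. By the criterion at the end of §4, $P=S_{t'}^\psi$, so (4.3) holds. ∎

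Proposition 4.2 now holds in all three cases. Together with Proposition 4.1, this proves the Theorem.
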